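\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}
\title[Characterizing $q$-complete manifolds]{Characterizing $q$-complete manifolds up to diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth manifolds carry a $q$-complete complex structure. For $2\le q\le n$, an almost complex structure on a $2n$-manifold is homotopic to a $q$-complete one exactly when the manifold has an exhausting Morse function with no critical points of index above $n+q-1$. This extends Eliashberg's characterization of Stein manifolds to every $q$. The handles are attached after remodeling the complex points of their attaching spheres by a small isotopy.
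\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complex manifold of dimension $n$, and let $L_\phi(w)=\sum\phi_{z_j\bar z_k}w_j\bar w_k$ denote the Levi form of a smooth real function $\phi$. Following Andreotti and Grauert \cite{AG}, we call $\phi$ {\it $q$-convex} if $L_\phi$ has at least
$$p=n-q+1$$
positive eigenvalues at every point. The manifold is {\it $q$-complete} if it has a $q$-convex exhaustion function. The $1$-complete manifolds are the Stein manifolds.

This condition restricts the topology of $X$ in a well known way, see \cite{So}. A $q$-convex exhaustion can be perturbed to a Morse function. At a critical point its real Hessian satisfies $H(w)+H(Jw)=4L_\phi(w)$. A real subspace of dimension greater than $2n-p$ meets any complex $p$-dimensional subspace in a set containing a complex line. Hence all Morse indices are at most $2n-p=n+q-1$. The problem we study is whether this bound and the existence of an almost complex structure are the only restrictions.

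For $q=1$ and $n>2$ the answer is yes, by the theorem of Eliashberg \cite{El}. His construction also works inside a given complex manifold, see \cite{FS,Go,CE}. For $q=n$, every connected noncompact complex manifold is $n$-complete \cite{GW}, so the question becomes one of integrability. Landweber \cite{La} proved integrability up to homotopy for open manifolds with no cohomology above degree $n$, and Adachi \cite{Ad} enlarged this range; see \cite{Sa} for recent work. For $1<q<n$, the closest results we know are those of Slapar \cite{S1,S2}. He showed that a compact real submanifold of codimension $2$ has $(n-1)$-complete tubular neighborhoods after a small isotopy, if $n\ge3$. (His terminology counts the positive eigenvalues, so these neighborhoods are called $2$-complete in \cite{S1}.) We have not found a converse to the index bound in the literature for any $q$ in this range.

Our results are the following.

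\begin{theorem}\label{thm1}
Let $2\le q\le n$ and let $J$ be an almost complex structure on a smooth $2n$-manifold $M$ without boundary. The following are equivalent:
\begin{itemize}
\item[i)] $J$ is homotopic to an integrable structure for which $M$ is $q$-complete,
\item[ii)] $M$ has an exhausting Morse function whose critical points all have index at most $n+q-1$.
\end{itemize}
\end{theorem}

\begin{remark}
The number of critical points may be infinite. Together with \cite{El}, the theorem describes the $q$-complete manifolds of every complex dimension $n\ge3$ up to diffeomorphism, for all $q$.
\end{remark}

\begin{theorem}\label{thm2}
Let $2\le q\le n$ and let $X$ be a complex $n$-manifold with an exhausting Morse function whose indices are at most $n+q-1$. Then the identity map of $X$ is isotopic, through open embeddings $X\to X$, to an embedding with $q$-complete image.
\end{theorem}

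In particular, an open subset of $\C^n$ is isotopic to a $q$-complete one if and only if it satisfies ii).

The main difficulty is a handle of index exactly $n+q-1$. Its attaching sphere cannot in general be freed of complex points, and these can prevent us from rounding the corner of the handle. We treat them with the method of Slapar \cite{S1}, which has two parts. First, the quadratic model at a complex point may be changed by a small isotopy, and a detour through nonreal coefficients avoids unwanted new points. Second, two models can be joined along the radius with arbitrarily small error, if the transition is governed by a high root of the radius. The first part leads to Proposition \ref{model}, where the complex points need not be isolated or nondegenerate. The second gives the shape (\ref{profile}) of the handle. No isotropy condition on the attaching sphere is needed.

The general scheme of attaching thin handles is that of \cite{LM,El}, and the passage to infinitely many handles follows \cite{FS}. Theorem \ref{thm1} also needs an integrable structure to start from, and Section \ref{haefliger} supplies it.

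\section{Complex points of attaching spheres}

We fix $2\le q\le n$, so that $1\le p\le n-1$. A {\it $q$-convex pair} $(W,\phi)$ consists of a compact smooth domain $W\subset X$ and a $q$-convex function $\phi$ near $W$, such that $\phi|_W$ attains its maximum exactly on $\Sigma=\del W$ and $d\phi\neq0$ there. In this section the maximum is $0$. Let $D\subset X\setminus\mathrm{int}\,W$ be an embedded $k$-disc, $1\le k\le 2n-p$, which meets $\Sigma$ transversely along $S=\del D=D\cap W$.

We say that a real $k$-plane in $T_xX$ has {\it maximal rank} if its complex span has dimension $\min(k,n)$. To give $D$ this property we use Gromov's theorem on directed embeddings (\cite{Gr}, \S2.4.5, and \cite{EM}, \S19.4), in the following form.

Let $\cA$ be an open set of tangent $m$-planes of a manifold of dimension greater than $m$. Assume that for each $(m-1)$-plane $\tau$, the vectors $u$ with $\tau+\R u\notin\cA$ either fill the tangent space or form a subspace of codimension at least $2$. A {\it formal solution} is an embedding of a compact $m$-manifold, together with a homotopy of its tangent planes to planes in $\cA$. It is {\it genuine} where this homotopy is constant. The theorem says that a formal solution which is genuine near a closed set can be deformed to a genuine one, through formal solutions and without change near that set. The underlying isotopy can be taken $\cC^0$ small.

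\begin{proposition}\label{rank}
After an isotopy of $X$ that preserves $W$ and is supported near $D$, all tangent planes of $D$ have maximal rank.
\end{proposition}

\begin{proof}
For $k=1$ there is nothing to prove. Let $\cA_X$ be the set of $k$-planes of maximal rank. Choose a vector field $v$ along $\Sigma$ that points out of $W$ and is tangent to $D$ along $S$. Let $\cA_\Sigma$ be the set of $(k-1)$-planes $\tau\subset T\Sigma$ with $\tau+\R v\in\cA_X$.

Both sets satisfy Gromov's hypothesis. For $\cA_X$, the set of excluded vectors is the whole space, or $\tau$, or a proper complex subspace. For $\cA_\Sigma$, the complex subspace in the third case contains $v$. It is therefore transverse to $T\Sigma$ and meets it in codimension at least $2$.

Since $D$ is contractible, there is a homotopy $\tau_t$ from $TD$ to a field of planes in $\cA_X$. Along $S$, continue $v$ to nonzero vectors $v_t\in\tau_t$. As $GL_n(\C)\to\C^n\setminus\{0\}$ is a fibration, there are complex linear automorphisms $g_t$ of $TX|_D$ with $g_0=\mathrm{id}$ and $g_tv=v_t$ along $S$. Replacing $\tau_t$ by $g_t^{-1}\tau_t$, we get $v\in\tau_t$ along $S$.

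Now $\tau_t\cap T\Sigma$ makes $S$ a formal solution for $\cA_\Sigma$, and we deform it to a genuine one. By isotopy extension and homotopy extension, this deformation extends to the formal solution on $D$, with $D$ remaining tangent to $v$ along its boundary. The result is genuine along $S$, and we can make it genuine near $S$ because $\cA_X$ is open. A second application of Gromov's theorem, relative to the boundary, finishes the proof.
\end{proof}

From now on $D$ has maximal rank. Let $y=(y_1,\ldots,y_d)$, $d=2n-k$, be real defining functions with independent differentials for a slightly larger disc, and put $E=\ker\del y$. Along $D$ the map $\del y$ has rank $\min(n,d)$. This rank is at least $p+1$ if $d>p$. If $d=p$, it equals $p$, and $E$ is a complex bundle of rank $n-p\geq1$ near $D$.

Suppose that $d=p$. We call $x\in S$ a {\it complex point} if
$$\del\phi=c\cdot\del y\quad\text{at $x$, for some } c\in\C^p.$$
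Here and below the dot product is bilinear. These are the points where all of $E$ is tangent to $S$. The vector $c$ is not real, since $D$ is transverse to $\Sigma$. We call the complex point {\it convex} if some $w\in E_x$ satisfies
\begin{equation}\label{convex}
L_\phi(w)>(c\cdot\omega)\,\big(\omega\cdot L_y(w)\big)\quad\text{for all unit }\omega\in\R^p\text{ with } c\cdot\omega\in\R,
\end{equation}
where $L_y=(L_{y_1},\ldots,L_{y_p})$.

\begin{proposition}\label{model}
Let $d=p$. There are $\cC^1$ small perturbations $\phi'$ of $\phi$ and $y'$ of $y$, supported in a given neighborhood of $S$, such that $\phi'$ is $q$-convex and all complex points of $S'=\{\phi'=0,\ y'=0\}$ are convex.
\end{proposition}

\begin{proof}
We first make $\phi$ very convex on the thin walls of a fine grid. We then perturb $y$ so that all complex points move into the walls.

Fix a Hermitian metric. Near $S$ we write
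$$\del\phi=c\cdot\del y+\sigma,\qquad b=\mathrm{Im}\,c,$$
where $\sigma$ vanishes on $E^\perp$. The complex points form the compact set $Z=S\cap\{\sigma=0\}$, on which $b\ne0$. Choose a small compact neighborhood $R\subset X$ of $Z$ on which $b\neq0$. Then also $c\cdot b\ne0$ on $R$.

Cover $R$ by finitely many open sets $U_\nu\Subset U'_\nu$, each relatively compact in a small chart. As $E\ne0$, we can choose the real coordinates $\ell_{\nu1},\ldots,\ell_{\nu,2n}$ of these charts so that every $\del\ell_{\nu i}|_E$ has norm at least $c_0>0$. Let $0\le\chi_\nu\le1$ be supported in the chart and equal to $1$ on $U'_\nu$.

Let $\lambda$ be large and $\eta>0$ small. There are a number $\kappa>0$ and a smooth $1$-periodic function $\Theta$ with $\Theta''\ge-\eta$ everywhere and $\Theta''\ge\lambda$ on $[-\kappa,\kappa]$. For small $\delta>0$ we put
$$\gamma=\delta^2\sum_{\nu,i}\chi_\nu\Theta(\ell_{\nu i}/\delta),\qquad\phi'=\phi+\gamma.$$
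The constants in the symbols $O(\cdot)$ below may depend on $\Theta$, but not on $\delta$. We have $d\gamma=O(\delta)$ and
\begin{equation}\label{gamma}
L_\gamma=\sum_{\nu,i}\chi_\nu\Theta''(\ell_{\nu i}/\delta)|\del\ell_{\nu i}|^2+O(\delta).
\end{equation}
So $\phi'$ is $q$-convex if $\eta$, and then $\delta$, are small enough.

Let $\cG$ be the set of points that lie in some $U'_\nu$ and at which some $\ell_{\nu i}/\delta$ is at distance less than $\kappa$ from $\Z$. There is $\kappa'>0$, independent of $\delta$, with the following property. A chain of points of $R\setminus\cG$ that starts in $U_\nu$ and has steps shorter than $\kappa'\delta$ cannot cross a wall of the $\nu$-th grid, so it stays in one coordinate cube of side $\delta$. Hence $R\setminus\cG$ is a finite union of compact pieces of diameter $O(\delta)$, at mutual distance at least $\kappa'\delta$.

On each piece $P$, the norm of $\rho=(\sigma+\del\gamma)|_E$ varies by at most $m\delta$, with $m$ independent of $\delta$ and $P$. If $|\rho|\ge\delta$ on $P$, we set $u_P=0$. Otherwise $|\rho|\le(m+1)\delta$ on $P$. We then choose $x_P\in P$ and a coordinate $\ell$ of a chart with $x_P\in U_\nu$, and set
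$$u_P=m'\delta\,(\ell-\ell(x_P)),\qquad m'=\frac{m+2}{c_0\min_R|c\cdot b|}.$$
Let $u=\sum\chi_Pu_P$, where the cutoff functions $\chi_P$ equal $1$ near $P$, have disjoint supports within distance $\kappa'\delta/2$ of $P$, and have $j$-th derivatives $O(\delta^{-j})$. Then $u=O(\delta^2)$, $du=O(\delta)$, the second derivatives of $u$ are $O(1)$, and
\begin{equation}\label{gap}
\big|(\sigma+\del\gamma-(c\cdot b)\del u)|_E\big|\ge\delta\quad\text{on }R\setminus\cG.
\end{equation}
We define $y'=y+ub$.

Let $x\in S'$ be a complex point, with $\del\phi'=c'\cdot\del y'$. For small $\delta$ it is close to $Z$, so it lies in $R$. At $x$ we have
$$(c'-c)\cdot\del y'=\del\phi'-c\cdot\del y'=\sigma+\del\gamma-(c\cdot b)\del u+O(\delta^2).$$
On $E^\perp$ the form $\sigma$ vanishes and $\del y'$ is uniformly invertible, which gives $c'-c=O(\delta)$. On $E$ we have $\del y'=O(\delta)$, so the left side is $O(\delta^2)$ there. By (\ref{gap}), the point $x$ lies in $\cG$ when $\delta$ is small.

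Let $\ell_{\nu i}$ define a wall containing $x$. There is a unit vector $w\in\ker\del y'$ with $|\del\ell_{\nu i}(w)|\ge c_0/2$. By (\ref{gamma}),
$$L_{\phi'}(w)\ge\lambda c_0^2/4-C+O(\delta),$$
where $C$ depends only on $\phi$ and the charts, for $\eta\le1$. If $c'\cdot\omega$ is real, then $b\cdot\omega=O(\delta)$. Therefore
$$\omega\cdot L_{y'}=\omega\cdot L_y+(\omega\cdot b)L_u+O(\delta)=\omega\cdot L_y+O(\delta).$$
So the right side of (\ref{convex}) for $\phi',y'$ is at most $\max_R|c|\,\|L_y\|+O(\delta)$. We choose first $\lambda$ large and then $\delta$ small, and (\ref{convex}) follows.
\end{proof}

The next statement explains the role of convex points. Put $r=|y|$. Where $r>0$, let $\omega=y/r$ and $N_\omega=|\del y|^2-|\omega\cdot\del y|^2\ge0$. For a function $\Psi=\Psi(\phi,r)$ we write
$$\alpha=\Psi_\phi,\qquad\beta=\Psi_r/r,$$
and we let $Q$ be the Hessian of $\Psi$ in its two real variables. The chain rule gives
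\begin{equation}\label{levi}
L_\Psi=\alpha L_\phi+\beta r\,\omega\cdot L_y+\beta N_\omega+Q(\del\phi,\del r).
\end{equation}

\begin{proposition}\label{corner}
Assume that $d>p$, or that $d=p$ and all complex points of $S$ are convex. Then there is $\eps>0$ with the following property. Let $x$ be a point within distance $\eps$ of $S$, with $r(x)>0$, at which
\begin{equation}\label{cone}
\alpha\ge0,\quad\beta\ge0,\quad\alpha+\beta>0,\quad Q\ge-\eps(\alpha+\beta)I.
\end{equation}
Then $\del\Psi\ne0$ at $x$, and $L_\Psi$ has at least $p-1$ positive eigenvalues on $\ker\del\Psi$.
\end{proposition}

\begin{proof}
The form $\del\Psi$ is a positive multiple of
$$\xi=(1-\theta)\del\phi+\theta\,\omega\cdot\del y,\qquad\theta=\frac{\beta r}{\alpha+\beta r}\in[0,1].$$
Near $S$ we have $\xi\neq0$ for all $\theta$ and $\omega$, by transversality. Suppose there are counterexamples with $\eps\to0$, normalized by $\alpha+\beta=1$. We may assume that $x$ converges to a point of $S$ and that $\alpha,\omega,\theta$ converge. The hyperplanes $\ker\xi$ then converge too. By (\ref{levi}), the forms $L_\Psi$ are bounded below by forms converging to $\alpha L_\phi+\beta N_\omega$. So this limit has fewer than $p-1$ positive eigenvalues on the limiting hyperplane.

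If $\alpha>0$ in the limit, this contradicts the $q$-convexity of $\phi$. Hence $\alpha\to0$ and $\beta\to1$. The rank of $N_\omega$ on a hyperplane is at least $\mathrm{rank}\,\del y-2$, which excludes $d>p$. So $d=p$, the form $N_\omega$ has rank $p-1$, and $\xi$ must vanish on its kernel. This means that $\xi=c'\cdot\del y$ with $c'\cdot\omega=0$. It follows that $\theta<1$, and that the limit point is a complex point with
$$c\cdot\omega=-\theta/(1-\theta).$$
By (\ref{convex}), the form $B=(1-\theta)L_\phi+\theta\,\omega\cdot L_y$ is positive on some $w\in E$.

The forms $\del\phi$ and $\omega\cdot\del y$ are independent over $\C$ at the limit point, since otherwise $c=(c\cdot\omega)\omega$ would be real. So their common kernels $V$ along the sequence converge to a subspace $V_\infty$ of codimension $2$. It contains $E$, and $N_\omega$ is positive definite on $V_\infty/E$, which has dimension $p-2$. Thus $B+tN_\omega$ has at least $p-1$ positive eigenvalues on $V_\infty$ for some fixed large $t$. The same then holds on $V$, far enough along the sequence.

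On $V\subset\ker\del\Psi$ the last term of (\ref{levi}) vanishes, so
$$\frac{L_\Psi}{\alpha+\beta r}=(1-\theta)L_\phi+\theta\,\omega\cdot L_y+\frac{\beta}{\alpha+\beta r}N_\omega.$$
The last coefficient tends to infinity and $N_\omega\ge0$. So $L_\Psi$ eventually has $p-1$ positive eigenvalues on $V$, a contradiction.
\end{proof}

\section{Integrable structures on open manifolds}\label{haefliger}

In this section we prove the following proposition, by an argument independent of the previous section.

\begin{proposition}\label{integrable}
Let $n\geq2$. An almost complex structure on a $2n$-manifold without compact components is homotopic to an integrable one.
\end{proposition}

Let $\Gamma$ be the groupoid of germs of local biholomorphisms of $\C^n$, and let $B\Gamma$ be Haefliger's classifying space. Put $G=U(n)$. The unitary frame bundle $\cF$ of the normal bundle over $B\Gamma$ is a $G$-space which models the homotopy fiber of $B\Gamma\to BG$. We use two known results, see \cite{Ha,La}.
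\begin{itemize}
\item An almost complex structure on an open $2n$-manifold is homotopic to an integrable one if the classifying map of the complex tangent bundle lifts to $B\Gamma$.
\item The space $\cF$ is $(n-1)$-connected.
\end{itemize}
An open $2n$-manifold has the homotopy type of a complex of dimension at most $2n-1$, and the Schubert cells of $BG$ have even dimension. So it is enough to lift the finite $(2n-2)$-skeleton $K$ of $BG$. If $\tilde K$ is the principal $G$-bundle over $K$, we need a section of $\tilde K\times_G\cF\to K$.

For a pointed $G$-space $Z$, let $\Pi(Z)$ be the group of fiberwise stable homotopy classes of sections of $\tilde K\times_GZ\to K$. This is the degree zero part of a homology theory in $Z$. It inverts $G$-maps that are ordinary weak equivalences, and it commutes with mapping telescopes because $K$ is finite. The skeleta of $K$ give $\Pi(Z)$ a finite filtration. Its quotients are subquotients of finite sums of the stable homotopy groups
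\begin{equation}\label{filtration}
\pi_i^s(Z),\qquad i=0,2,\ldots,2n-2.
\end{equation}

For an unpointed $G$-space $F$, let $SF$ be the mapping cone of $F_+\to S^0$. The {\it stable Euler class} $e(F)\in\Pi(SF)$ is the image of $1\in\Pi(S^0)$, and it is natural in $F$. By \cite{KW}, Section 3, a fibration with $r$-connected fiber over a complex of dimension at most $2r+1$ has a section if this class vanishes. We must therefore show that $e(\cF)=0$.

Let $T\subset G$ be the diagonal torus and $N$ its normalizer. Let $T_m\subset T$ and $N_m\subset N$ be the finite subgroups of matrices whose nonzero entries are $m$-th roots of unity. The linear actions on $\C^n$ define {\it flat} $\Gamma$-structures on $BT_m$ and $BN_m$. The use of these subgroups together with the transfer goes back to \cite{BG,Mi}.

\begin{lemma}\label{divisible}
For every integer $c\ge1$ there is $m$ such that $e(G/N_m)$ is $c$ times the image of an element of $\Pi(S(G/T_m))$.
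\end{lemma}

\begin{proof}
The degree on a fiber is a ring homomorphism $\Pi(S^0)\to\Z$ with finite nilpotent kernel. For $H=T$ or $N$, the Becker--Gottlieb transfer \cite{BG} is an element $t_H\in\Pi((G/H)_+)$ whose image in $\Pi(S^0)$ has degree $\chi(G/H)$. The space $G/N$ is rationally acyclic, so $\chi(G/N)=1$. Multiplying $t_N$ by a unit of $\Pi(S^0)$, we get an element $t$ that maps to $1$. Since $\chi(G/T)=n!$, rational acyclicity also shows that $n!\,t$ and the image of $t_T$ differ by a torsion element.

Let $A_m$ and $A'_m$ be the mapping cones of $(G/T_m)_+\to(G/T)_+$ and $(G/N_m)_+\to(G/N)_+$. Let $A$ and $A'$ be their telescopes over $m=1!,2!,3!,\ldots$. Both $G/T_m\to G/T$ and $G/N_m\to G/N$ are bundles with fiber $T/T_m$. Passing from $m$ to $jm$ induces the $j$-th power map of this torus, which is zero on reduced homology modulo any prime dividing $j$. Hence $A$ and $A'$ are acyclic modulo every prime, and $\Pi(A)$, $\Pi(A')$ are $\Q$-vector spaces.

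It follows that the image of $t$ in $\Pi(A')$ is $c$ times the image of $t_T/(c\,n!)\in\Pi(A)$. A relation of this form then already holds in $\Pi(A'_m)$ for some finite $m$. Collapsing $G/T$ and $G/N$ to points gives compatible maps $A_m\to S(G/T_m)$ and $A'_m\to S(G/N_m)$. The second one sends the image of $t$ to $e(G/N_m)$.
\end{proof}

The next lemma uses foliations by orbits of diagonal groups, as in \cite{Bo,Me}. What matters is that the bound does not depend on $m$.

\begin{lemma}\label{bounded}
There is an integer $c\geq1$ such that, for every $m$, the flat structure on $BT_m$ is pulled back from a $\Gamma$-structure on a space $Y_m$ whose normal frame bundle $F_m$ satisfies $c\,\Pi(SF_m)=0$.
\end{lemma}

\begin{proof}
The first $n$ elementary symmetric functions on $\C^{2n}$ define an $n$-dimensional cone. Rational subspaces are Zariski dense in the Grassmannian. So there is an $n$-dimensional subtorus $H_0\subset(\C^*)^{2n}$ whose Lie algebra $\mathfrak h_0$ meets this cone, and each coordinate $n$-plane, only at $0$. Write $H_0$ as the kernel of a surjection
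$$t\mapsto\prod t_j^{b_j}\in(\C^*)^n,\qquad b_1,\ldots,b_{2n}\in\Z^n.$$
Any $n$ of the vectors $b_j$ are independent. Choose $a_1,\ldots,a_n\in\Z^n$ so that any $n$ of all the $3n$ vectors are independent, and put
$$H_m=\Big\{(s,t)\in(\C^*)^n\times(\C^*)^{2n};\ \prod s_i^{ma_i}\prod t_j^{b_j}=1\Big\}.$$
This is a torus of dimension $2n$. It contains $T_m\times\{1\}$ and $\{1\}\times H_0$, and $H_m/H_0\cong(\C^*)^n$.

Let $U\subset\C^{3n}$ be the set of points with at most $n$ vanishing coordinates. Its complement is a union of subspaces of real codimension $2n+2$, so $U$ is $2n$-connected. By the independence of the vectors, $H_m$ acts on $U$ with discrete stabilizers. The orbits form a holomorphic foliation of codimension $n$.

Put $Y_m=EH_m\times_{H_m}U$. The principal bundle $EH_m\times U\to Y_m$ has local sections whose $U$-component lies in a holomorphic transversal of the foliation. Two such sections differ by a function with values in $H_m$. By the implicit function theorem, each value of this function determines a germ of a biholomorphism between the two transversals. These germs form a cocycle, which defines a $\Gamma$-structure on $Y_m$. Its normal bundle $\nu$ satisfies
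\begin{equation}\label{normal}
\nu\oplus\C^{2n}\cong EH_m\times_{H_m}(U\times\C^{3n}).
\end{equation}
The group $T_m$ fixes the point $(0,\ldots,0,1,\ldots,1)$ with $n$ zeros, and acts in the standard way on the transversal $\C^n\times\{(1,\ldots,1)\}$ through it. So the resulting map $BT_m\to Y_m$ induces the flat structure.

We now bound the odd homology of $F_m$. Let $H^c_m$ and $H^c_0$ be the maximal compact subgroups. The maps $Y_m\to BH_m$ and $BU(n)\to BU(3n)$ are $(2n+1)$-connected. By (\ref{normal}) they induce a $2n$-connected map of homotopy fibers $F_m\to U(3n)/H^c_m$.

The rational cohomology of $U(3n)/H^c_0$ is computed by the Koszul complex $\Q[\mathfrak h_0]\otimes\Lambda(\xi_1,\ldots,\xi_{3n})$. Here $\xi_i$ has degree $2i-1$ and $d\xi_i$ is the $i$-th elementary symmetric function. In degrees up to $2n$ only $\xi_1,\ldots,\xi_n$ occur, and their differentials form a regular sequence by the choice of $\mathfrak h_0$. So the integral homology of $U(3n)/H^c_0$ is finite in odd degrees below $2n$.

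There is a fibration
$$U(3n)/H^c_0\to U(3n)/H^c_m\to(\mathbb{CP}^\infty)^n.$$
Its fiber does not depend on $m$, and its base has only even cells. By the Serre spectral sequence, one integer independent of $m$ annihilates $H_j(F_m;\Z)$ for all odd $j<2n$. The positive stable stems are finite, so the Atiyah--Hirzebruch spectral sequence gives such an integer for the reduced stable homotopy groups of $F_m$ in these degrees. These groups include the groups (\ref{filtration}) for $Z=SF_m$, apart from $\pi_0^s(SF_m)=0$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integrable}]
Take $c$ from Lemma \ref{bounded}, and then $m$ from Lemma \ref{divisible}. The frame bundles of the flat structures on $BN_m$ and $BT_m$ map to $G/N_m$ and $G/T_m$ by $G$-maps that are weak equivalences. So the flat structure on $BN_m$ gives a homomorphism $\Pi(S(G/N_m))\to\Pi(S\cF)$, which takes $e(G/N_m)$ to $e(\cF)$. By Lemma \ref{bounded}, its composition with $\Pi(S(G/T_m))\to\Pi(S(G/N_m))$ factors through $\Pi(SF_m)$. Hence $e(\cF)$ lies in the image of $c\,\Pi(SF_m)=0$.
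\end{proof}

\section{Proofs of the main theorems}

\begin{proposition}\label{handle}
Let $2\le q\le n$ and let $(W,\phi)$ be a $q$-convex pair in $X$ with $\phi=0$ on $\del W$. Let $a>0$ and $W_a=\{x\in W;\ \phi(x)\le-a\}$. Let $V\subset X$ be obtained from $W$ by adding a collar and at most one handle, of index $k\le n+q-1$. Then there are a $q$-convex pair $(W',\phi')$ and a compactly supported isotopy of $X$ such that
\begin{itemize}
\item the isotopy is fixed on $W_a$ and moves $V$ onto $W'$,
\item $\phi'=\phi$ on $W_a$, and $\phi'>-a$ on $W'\setminus W_a$.
\end{itemize}
\end{proposition}

\begin{proof}
Any two thickenings of $W$ and the core disc of the handle are isotopic relative to $W_a$, so we may choose the shape of the handle. If there is no handle, we keep $(W,\phi)$. If $k=0$, we add a small coordinate ball $\{|z|\le\rho\}$ with the function $\frac a2(|z|^2/\rho^2-1)$.

Let $k\ge1$ and let $D$ be the core disc. By Proposition \ref{rank}, we may assume that $D$ has maximal rank. If $k=n+q-1$, we also apply Proposition \ref{model}. Since $(\phi,y)$ is a submersion near $S$, this changes $W$ and $D$ only by an isotopy supported near $S$. So Proposition \ref{corner} applies, and we fix its constant $\eps\le1/2$.

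{\it Step 1: extending $\phi$.} Extend $\phi$ from a neighborhood of $W$ to a smooth function $s$ near $W\cup D$, positive on $D\setminus S$. Let $\chi\ge0$ vanish near $W$ and equal $1$ on the part of $D$ where $s$ is not $q$-convex. Adding $C\chi|y|^2$ to $s$ adds $2C\chi|\del y|^2$ to its Levi form along $D$. Since $\del y$ has rank at least $p$, we may assume that $s$ is $q$-convex near $W\cup D$.

Along $D$, each of the forms
\begin{equation}\label{mix}
(1-t)L_s+tL_{|y|^2},\qquad 0\le t\le1,
\end{equation}
has at least $p$ positive eigenvalues. By compactness the same holds near $D$. Choose $0<a_0<a/2$ and $0<r_0<1$ so small that it holds on the compact tube $U=\{r\le2r_0,\ s\ge-2a_0\}$. We also require that $s=\phi$ near the points of $U$ with $|s|\le a_0$, and that these points are within distance $\eps$ of $S$.

{\it Step 2: the shape of the handle.} Let $0\le\chi_0\le1$ equal $1$ on $[0,r_0/2]$ and $0$ on $[r_0,\infty)$. Let $\chi_1$ be nondecreasing and smooth on $(0,\infty)$, with $\chi_1(t)=t^{1+\eps}/2$ for $t\le1$ and $\chi_1(t)=1$ for $t\ge2$. For $\eta>0$ and $0<r_1<r_0/4$, define $g$ by $g(r_0)=0$ and
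\begin{equation}\label{profile}
g'(r)=\eta\,\chi_0(r)\,\chi_1(r/r_1)\,r^{-\eps}.
\end{equation}
We fix $\eta$ so small that $2\eta<a_0$ and $\eta|\chi_0'|r^{-\eps}\le\eps$. Then, for any $r_1$,
\begin{equation}\label{slow}
-a_0<g\le0,\qquad g'\ge0,\qquad g''\ge-\eps(1+g'/r).
\end{equation}
On $[0,r_1]$ we have $g=g(0)+\mu r^2/2$, with $\mu=\eta r_1^{-1-\eps}/2$. The slope $\mu r_1$ tends to infinity as $r_1\to0$, and we fix $r_1$ so that $(\mu r_1)^2>4/\eps$. Put
$$s_1=-g(r_1),\qquad s_2=s_1+\frac{2}{\eps\mu}.$$
Then $0<s_1<s_2<-g(0)<a_0$. Choose a smooth function $h$ with $h(s)=s$ for $s\le s_1$, constant for $s\ge s_2$, and satisfying $0\le h'\le1$ and $h''\ge-\eps\mu$. We define
$$\Phi=h(s)+g(r),\qquad W'=W\cup\{x\in U;\ \Phi(x)\le0\}.$$
Outside $U$ we extend $\Phi$ by $s$, near $W\cap\{s\ge-2a_0\}$.

At points of $W'$ with $s>s_1$ we have $g(r)<-s_1$, so $r<r_1$. Also $\Phi\le s_2+g(0)<0$ where $r=0$. It follows that $d\Phi\ne0$ on $\{\Phi=0\}$. The domain $W'$ agrees with $W$ for $r\ge r_0$, and it is a tube of constant radius around $D$ for $s\ge s_2$. So it is $W$ with a handle attached along $D$.

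The function $\Phi(s,r)$ satisfies (\ref{cone}) on $W'\cap U\cap\{r>0\}$. For $s\le s_1$ this is (\ref{slow}). For $s>s_1$ we have $\beta=g''=\mu$ and $h''\ge-\eps\mu$.

{\it Step 3: the function.} Let $\cM(u,v)\geq\max(u,v)$ be a regularized maximum. It is smooth and convex, its partial derivatives are nonnegative with sum $1$, and it equals $\max(u,v)$ when $|u-v|\ge1$. Let $B=2+\max_{W'}s$, and put
$$\Psi=\cM(s-B,\Lambda\Phi).$$
For large $\Lambda$ we have $\Psi=s-B$ where $-2a_0\le s\le-a_0$, and also near $\{r=0\}$. We extend $\Psi$ by $s-B$ to the rest of $W'$. Then $\Psi=\Lambda\Phi$ near $\del W'$, and $\Psi<0$ in the interior of $W'$.

We claim that at each point of $W'$ the form $L_\Psi+A|\del\Psi|^2$ has at least $p$ positive eigenvalues for some $A\ge0$. There are three cases.
\begin{itemize}
\item At points with $s\le-a_0$, or $r=0$, or $r\ge r_0$, and at points outside $U$, the function $\Psi$ is locally a convex function of $s$ with positive derivative. So it is $q$-convex.
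\item At points with $s\ge a_0$, the function $h$ is constant and $r<r_1$. So $L_\Psi$ is bounded below by a positive multiple of one of the forms (\ref{mix}).
\item At the remaining points, both $s-B$ and $\Lambda\Phi$ satisfy (\ref{cone}). These conditions are preserved by convex combinations and by increasing $Q$, so $\Psi$ satisfies them too. Proposition \ref{corner} gives $p-1$ positive eigenvalues on $\ker\del\Psi$, and a large $A$ gives one more.
\end{itemize}
By compactness, one $A$ works on all of $W'$. Choose a smooth convex increasing function $\zeta$ with $\zeta(t)=t+B$ for $t\le-B-2a_0$ and $\zeta''\ge A\zeta'$ for $t\ge-B-a_0$. Since $\Psi\ge s-B$, the function $\phi'=\zeta\circ\Psi$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that the critical values of the Morse function are distinct. Exhaust $X$ by regular sublevel sets $\emptyset=M_0\subset M_1\subset\cdots$, each obtained from the previous one by adding a collar and at most one handle.

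We construct diffeomorphisms $f_j$ of $X$ and $q$-convex pairs $(W_j,\phi_j)$ with $W_j=f_j(M_j)$, starting from $f_0=\mathrm{id}$ and $K_0=\emptyset$. Suppose that $f_j$, $\phi_j$ and $K_{j-1}$ are given. Composing $\phi_j$ with a convex increasing function, without changing it on $K_{j-1}$, we make its boundary value larger than $j$. Choose $b_j\ge j$ below this value, and so close to it that
$$K_j=\{x\in W_j;\ \phi_j(x)\le b_j\}$$
contains a neighborhood of $K_{j-1}\cup f_j(M_{j-1})$. We apply Proposition \ref{handle} with $V=f_j(M_{j+1})$ and $W_a=K_j$. This gives $f_{j+1}$, isotopic to $f_j$ relative to $f_j^{-1}(K_j)$. It also gives $\phi_{j+1}$, which equals $\phi_j$ on $K_j$ and exceeds $b_j$ on $W_{j+1}\setminus K_j$.

The sets $f_j^{-1}(K_j)\supset M_{j-1}$ increase and exhaust $X$. So the concatenated isotopies are eventually stationary on each compact set. They define an isotopy through open embeddings from the identity to $f=\lim f_j$, whose image is $\Omega=\bigcup K_j$. The function $\phi=\lim\phi_j$ is $q$-convex on $\Omega$, and $\{\phi\le b_j\}=K_j$ is compact for every $j$. Since $b_j\to\infty$, the domain $\Omega$ is $q$-complete.
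\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We showed in the introduction that i) implies ii). Assume ii). There are no critical points of index $2n$, so $M$ has no compact components. By Proposition \ref{integrable}, $J$ is homotopic to an integrable structure $J_0$. Theorem \ref{thm2} for $X=(M,J_0)$ gives open embeddings $f_t\colon M\to M$, with $f_0=\mathrm{id}$ and $f_1(M)$ $q$-complete. The structures $f_t^*J_0$ join $J_0$ to the $q$-complete structure $f_1^*J_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} M. Adachi, \emph{Construction of complex structures on open manifolds}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 222--224.

\bibitem{AG} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962), 193--259.

\bibitem{BG} J. C. Becker and D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

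\bibitem{Bo} R. Bott, \emph{On topological obstructions to integrability}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1, 27--36.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem{El} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990), 29--46.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{FS} F. Forstneri\v c and M. Slapar, \emph{Stein structures and holomorphic mappings}, Math. Z. \textbf{256} (2007), 615--646.

\bibitem{Go} R. E. Gompf, \emph{Constructing Stein manifolds after Eliashberg}, arXiv:0810.4511.

\bibitem{GW} R. E. Greene and H. Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier \textbf{25} (1975), 215--235.

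\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Ha} A. Haefliger, \emph{Homotopy and integrability}, Manifolds--Amsterdam 1970, Lecture Notes in Math. \textbf{197}, Springer, 1971, 133--163.

\bibitem{KW} J. R. Klein and E. B. Williams, \emph{Homotopical intersection theory, I}, Geom. Topol. \textbf{11} (2007), 939--977.

\bibitem{La} P. S. Landweber, \emph{Complex structures on open manifolds}, Topology \textbf{13} (1974), 69--75.

\bibitem{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Embedding and surrounding with positive mean curvature}, Invent. Math. \textbf{77} (1984), 399--419.

\bibitem{Me} L. Meersseman, \emph{A new geometric construction of compact complex manifolds in any dimension}, Math. Ann. \textbf{317} (2000), 79--115.

\bibitem{Mi} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.

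\bibitem{Sa} F. Samuelsen, \emph{On the homology of $B\Gamma_n^{\C}$ and its application to complex structures on open manifolds}, arXiv:2504.10610.

\bibitem{S1} M. Slapar, \emph{Modeling complex points up to isotopy}, arXiv:1111.4590.

\bibitem{S2} M. Slapar, \emph{On complex points of codimension 2 submanifolds}, arXiv:1312.2262.

\bibitem{So} G. Sorani, \emph{Omologia degli spazi $q$-pseudoconvessi}, Ann. Scuola Norm. Sup. Pisa \textbf{16} (1962), 299--304.

\end{thebibliography}

\end{document}
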